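\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\supp}{supp}

\title{Volume comparison along Ricci flow\\ \large and the optimal no-local-collapsing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Bishop--Gromov inequality, up to a dimensional factor, on each time slice of an arbitrary complete Ricci flow. The model at time $t$ is the hyperbolic space with $Rc=-\frac{1}{2t}g$. We also determine the optimal rate at which non-collapsing propagates in the theorems of Perelman, Wang, Jian and Chan--Ma--Zhang, and we weaken their hypotheses. As an application, we obtain the sharp upper bound for the volume entropy along the Ricci flow.
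\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, a \emph{complete Ricci flow} $\{(M^m,g(t)),\,t\in I\}$, $m\geq 2$, is a smooth solution of
\[
\partial_t g=-2Rc
\]
on a connected manifold, all of whose time slices are complete. The curvature is not assumed to be bounded. We write $d_t$, $B_t(x,r)$, $dv_t$ and $|\cdot|_t$ for the distance, balls, volume element and volume of $g(t)$, and $R_+=\max\{R,0\}$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $m$.

Perelman \cite[Theorem 8.2]{Pe} discovered that non-collapsing spreads from one controlled region of a Ricci flow to every point at bounded distance. Suppose that the flow has bounded curvature, and that
\begin{equation}\label{eq:base}
|Rm|\leq m^{-1}r_0^{-2}\ \text{ on } B_0(x_0,r_0)\times[0,r_0^2],\qquad |B_0(x_0,r_0)|_0\geq v\,r_0^m .
\end{equation}
The main theorem of B. Wang \cite[Theorem 1.1]{Wa} improves Perelman's theorem as follows (see also Q. S. Zhang \cite[Theorem 6.3.2]{Zh}). If $v=A^{-1}$, $A^{-1}r_0^2\leq t\leq r_0^2$ and $r\leq r_0$, then every ball $B_t(x,r)\subset B_t(x_0,Ar_0)$ on which $R(\cdot,t)\leq r^{-2}$ has volume at least $\kappa(m,A)r^m$. Wang also estimated the constant. At distance $A\sqrt t$ from a ball of volume ratio $v$, his bound is $v^{m+1}\exp(-5me^{500A^2}/v)$. He asked whether it can be brought to the form $v\,(30A)^{-m}$ that holds on Ricci-flat manifolds \cite[Theorem 7.3, Remark 7.4]{Wa}.

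The theorem has since been refined several times. Tian--Zhang \cite{TZ} obtained linear dependence on $v$ under a Ricci bound near $x_0$. Bamler \cite[Theorems 5.9 and 8.1]{Ba} proved a gradient estimate for the pointed Nash entropy, which gives exponential decay in the distance at the rate $\sqrt{2m/t}$. He also proved an upper volume bound of order $e^{C\rho^2/t}$ for balls of large radius $\rho$. Using these tools, Jian \cite[Theorem 1.2]{Ji} replaced the curvature condition in \eqref{eq:base} by a bound for $R$ on the worldline of $x_0$, for flows with a definite past. Chan--Ma--Zhang \cite[Theorem 1.12]{CMZ} weakened this to an integral bound. All these results assume bounded curvature. Recently Huang--Peng \cite{HP1,HP2} extended entropy monotonicity and pseudolocality to arbitrary complete flows.

Our point of view comes from comparison geometry. A complete flow that has existed for time $t$ satisfies $R\geq-\frac{m}{2t}$, with equality for the expanding hyperbolic space. Put
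\[
h_t=\sqrt{\frac{m-1}{2t}},\qquad V_t(r)=\text{volume of an $r$-ball in the hyperbolic $m$-space with } Rc=-\frac{g}{2t}.
\]
Up to dimensional factors, $V_t(r)$ equals $r^m$ for $r\leq\sqrt t$, and $t^{m/2}e^{h_tr}$ for $r\geq\sqrt t/2$. The flow provides no pointwise bound $Rc\geq-\frac{g}{2t}$. We show that volumes nevertheless behave as if it did.

\begin{theorem}[\textbf{Bishop--Gromov inequality along Ricci flow}]\label{thm:BG}
Let $\{(M^m,g(t)),\,0<t\leq T\}$ be a complete Ricci flow. For all $x\in M$, $t\in(0,T]$ and $0<r\leq\rho<\infty$,
\begin{equation}\label{eq:BG}
\frac{|B_t(x,\rho)|_t}{V_t(\rho)}\leq\frac{C}{V_t(r)}\int_{B_t(x,r)}\left(1+\min\{r^2,t\}R_+\right)^{\frac m2}dv_t .
\end{equation}
In particular, $|B_t(x,\rho)|_t\leq CV_t(\rho)$. If $R(\cdot,t)\leq r^{-2}+t^{-1}$ on $B_t(x,r)$, then
\[
\frac{|B_t(x,r)|_t}{V_t(r)}\geq c\,\frac{|B_t(x,\rho)|_t}{V_t(\rho)} .
\]
\end{theorem}

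The expanding hyperbolic space shows that \eqref{eq:BG} is sharp for all $r,\rho,t$, up to the value of $C$. In Wang's setting it gives the following.

\begin{theorem}[\textbf{Optimal no-local-collapsing}]\label{thm:NLC}
Let $\{(M^m,g(t)),\,0\leq t\leq r_0^2\}$ be a complete Ricci flow satisfying \eqref{eq:base}. If $0<t\leq r_0^2$, $0<r\leq r_0$, $x\in M$ and $R(\cdot,t)\leq r^{-2}$ on $B_t(x,r)$, then
\begin{equation}\label{eq:NLC}
r^{-m}|B_t(x,r)|_t\geq c\,v\,\exp\left(-\sqrt{\frac{m-1}{2t}}\;d_t(x_0,x)\right).
\end{equation}
The number $\sqrt{(m-1)/2}$ cannot be lowered in any dimension. This remains so if $t=r_0^2$ and the curvature of the flow is bounded.
\end{theorem}

Thus Wang's constant can be taken to be $c\,A^{-1}\exp(-\sqrt{(m-1)/2}\,A^{3/2})$. His question is also settled: the polynomial bound holds up to distance $\sqrt t$ and is false in general. The next theorem gives the same rate with much less information at the base point.

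\begin{theorem}[\textbf{No-local-collapsing along a worldline}]\label{thm:WL}
Let $\{(M^m,g(t)),\,0<t\leq T\}$ be a complete Ricci flow, $x_0\in M$, and $0<s\leq t\leq\min\{2s,T\}$. Set
\[
v=s^{-\frac m2}|B_s(x_0,\sqrt s)|_s,\qquad \Lambda=\frac1{\sqrt s}\int_s^t\sqrt{R_+(x_0,t')}\,dt' .
\]
If $x\in M$, $0<r\leq\sqrt t$ and $R(\cdot,t)\leq r^{-2}$ on $B_t(x,r)$, then
\begin{equation}\label{eq:WL}
r^{-m}|B_t(x,r)|_t\geq c\,v\,\exp\left(-\sqrt{m-1}\,\Lambda-h_t\,d_t(x_0,x)\right).
\end{equation}
\end{theorem}

For $t=2s$, Jian assumes $R(x_0,t')\leq A/(t-t')$, and Chan--Ma--Zhang assume $\int_s^t\sqrt{t-t'}\,R(x_0,t')\,dt'\leq A\sqrt s$. These conditions give $\Lambda\leq2\sqrt A$ and, by Cauchy--Schwarz, $\Lambda\leq\sqrt{2A+m}$, respectively. Our condition is weaker: it allows $R(x_0,t')\sim(t-t')^{-\alpha}$ for all $\alpha<2$, rather than $\alpha<\frac32$. On a hyperbolic cusp, the two sides of \eqref{eq:WL} agree up to a dimensional factor.

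The \emph{volume entropy} $\ent(g)$ of a closed Riemannian manifold is the exponential growth rate of the volume of balls in its universal cover. Applying Theorem \ref{thm:BG} to that cover, we obtain the following.

\begin{corollary}[\textbf{Volume entropy}]\label{cor:ent}
Every Ricci flow $\{(M^m,g(t)),\,0<t\leq T\}$ on a closed manifold satisfies $\ent(g(t))\leq\sqrt{\frac{m-1}{2t}}$. Equality holds for $g(t)=2(m-1)t\,g_{hyp}$, where $g_{hyp}$ has curvature $-1$.
\end{corollary}

By Kazaras--Song--Xu \cite{KSX}, this does not follow from the scalar curvature bound alone.

We now describe the proof. McCann--Topping \cite{MT} showed that two conjugate heat flows approach each other in the Wasserstein distance as time runs backward. In the dimensional form of this contraction, due to Bolley--Gentil--Guillin \cite{BGG} and, for evolving spaces, Kopfer--Sturm \cite{KS}, the speed of approach is bounded below in terms of the difference of the two entropies. The distance cannot become negative, so a large entropy difference forces a large distance at the final time. Formally, this gives the rate $\sqrt{m/(2t)}$.

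To reach $m-1$, with a bounded error and without curvature bounds, we work with a dual object. We take a subsolution $q$ of the heat equation that follows the first conjugate heat flow. We spread it over a neighborhood of growing radius $\ell(t)$, keeping the width of the front at most $1$. The front is so stiff that stretching in the direction of motion contributes only a lower order term. Hence only $m-1$ directions count, and the radius may grow according to $(m-1)(\ell+3)\ell'=\lambda^2$, where $\lambda$ is essentially the entropy difference. The resulting function is compactly supported, and its evolution is controlled by the area formula.

Section \ref{sec:heat} collects the facts we need about heat kernels and local functionals. Section \ref{sec:moving} contains the main estimate. Theorem \ref{thm:BG} is proved in Section \ref{sec:volume}, and Theorems \ref{thm:NLC} and \ref{thm:WL} in Section \ref{sec:nlc}. Section \ref{sec:hyp} gives an application to closed hyperbolic manifolds.

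\section{The heat kernel and the local functionals}\label{sec:heat}

For flows of bounded curvature, the material of this section goes back to \cite{Pe,HN,BZ,Ba,Wa,CMZ}. For complete flows, Huang--Peng \cite{HP1} (see also \cite[Sections 2--3]{HP2}) proved gradient and Laplacian bounds of the type below. They also proved the energy monotonicity and the entropy identity for smooth terminal data, by a duality argument of the kind used here. We include proofs because we need Dirac terminal data as well.

Write $\square=\partial_t-\Delta$ and $\square^*=-\partial_t-\Delta+R$. If $\square w=0$, then
\begin{equation}\label{eq:evol}
\square R=2|Rc|^2,\qquad \square\Delta w=2\langle Rc,\nabla^2w\rangle,\qquad \square|\nabla w|^2=-2|\nabla^2w|^2 .
\end{equation}

\begin{lemma}[\textbf{Maximum principle}, cf. B.-L. Chen \cite{Ch}]\label{lem:MP}
Let $\{(M,g(t)),\,s\leq t\leq T\}$ be a complete Ricci flow. Let $Z$ be continuous on $M\times[s,T]$ and smooth for $t>s$.

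(a) If $Z$ is bounded above, $\square Z\leq0$ and $Z(\cdot,s)\leq0$, then $Z\leq0$.

(b) If $\beta>0$ and $\square Z\leq-\beta Z^2$ wherever $Z>0$, then $Z\leq\frac1{\beta(t-s)}$ and $Z\leq\sup_MZ_+(\cdot,s)$.
\end{lemma}

\begin{proof}
Fix $o\in M$. For $t$ near a given $t_*$, the metric $g(t)$ is close to $g(t_*)$ on the compact set $\bar B_{t_*}(o,3k)$, so $B_t(o,k)\subset B_{t_*}(o,2k)$. Consequently $d_t(o,x)$ is proper on $M\times[s,T]$, and $d_t(x,y)$ is locally Lipschitz in $(x,y,t)$.

Perelman's estimate \cite[Lemma 8.3(a)]{Pe} bounds $\square d_t(o,\cdot)$ from below, in the barrier sense, outside a small ball about $o$. The bound depends only on the curvature in that ball. Hence, for a large $C_0$ depending on the flow, the function $\Gamma=\sqrt{1+d_t^2(o,\cdot)}+C_0(t-s)$ is touched from above at every point by a smooth function with $|\nabla\cdot|\leq1$ and $\square\geq0$ at that point.

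For (a), the function $Z-\epsilon(\Gamma+t-s)$ cannot have a positive maximum. For (b), consider on $\{\Gamma<k\}$ the function
\[
W=\frac1{\beta(t-s+\epsilon)}+\frac6{\beta(k-\Gamma)^2},
\]
where $\epsilon>0$ is any number with $Z(\cdot,s)\leq(\beta\epsilon)^{-1}$ on $\{\Gamma\leq k\}$. It satisfies $\square W>-\beta W^2$ in the barrier sense, so $Z-W$ has no positive maximum. Let $k\to\infty$.
\end{proof}

From now on $\{(M^m,g(t)),\,0<t\leq T\}$ is a complete Ricci flow. Part (b) gives $R\geq-\frac m{2t}$.

Let $\Omega_j$ be an exhaustion of $M$ by smooth bounded domains, with $\Omega_j=M$ if $M$ is closed. The Dirichlet heat kernels of the $\Omega_j$ increase to the minimal positive heat kernel $K(x,t;y,s)$ \cite[Theorem 24.40]{Chow}. It solves $\square K=0$ in $(x,t)$ and $\square^*K=0$ in $(y,s)$, and it satisfies the semigroup law. Put
\[
P_{s,t}\psi(x)=\int_MK(x,t;y,s)\psi(y)\,dv_s(y),
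\]
and let $P^j_{s,t}$ be the Dirichlet operators, extended by zero. Part (a) gives $P_{s,t}1=1$. Comparison with Dirichlet solutions, and $R\geq-\frac m{2t}$, give
\begin{gather}
P_{s,t}Z(\cdot,s)\leq Z(\cdot,t)\quad\text{if $Z$ is smooth, bounded below and }\square Z\geq0,\label{eq:super}\\
\int_MK(x,t;y,s)\,dv_t(x)\leq(t/s)^{\frac m2}.\label{eq:mass}
\end{gather}
By \eqref{eq:mass} and the local mean value inequality near $(x,t)$, the function $K(x,t;\cdot,s)$ is bounded.

\begin{lemma}[\textbf{Derivatives of heat solutions}]\label{lem:heat}
(a) If $\psi\in C_c^\infty(M)$, then $|\nabla P_{s,t}\psi|^2\leq P_{s,t}|\nabla\psi|^2$. If $\psi$ is smooth and $P_{s,t}|\nabla\psi|^2(x)<\infty$, then $P_{s,t}\psi^2(x)<\infty$, and at $x$ we have
\begin{equation}\label{eq:poincare}
P_{s,t}\psi^2-(P_{s,t}\psi)^2\leq2(t-s)P_{s,t}|\nabla\psi|^2 .
\end{equation}

(b) If $w$ is smooth on $M\times[s,T]$, with $\square w=0$ and $|\nabla w|\leq1$, then
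\begin{equation}\label{eq:lap}
|\Delta w|^2\leq2\Big(R+\frac m{t-s}\Big).
\end{equation}
If also $\Delta w(\cdot,s)$ is bounded, then $\epsilon R+2\Delta w$ is bounded below on $M\times[s,T]$ for each $\epsilon>0$.
\end{lemma}

\begin{proof}
(a) Let $\psi\in C_c^\infty(M)$ with $|\psi|\leq1$, and let $w=P_{s,t}\psi$. For $Z=(w^2+8)|\nabla w|^2$ we have
\[
\square Z\leq-2|\nabla w|^4-16|\nabla^2w|^2+8|\nabla w|^2|\nabla^2w|\leq-Z^2/81 .
\]
So $|\nabla w|$ is bounded, by Lemma \ref{lem:MP}(b). Applying \eqref{eq:super} to $-|\nabla w|^2$ gives the gradient estimate. Applying it next to $w^2+2(t-s)P_{s,t}|\nabla\psi|^2$ gives \eqref{eq:poincare}. The general case follows by truncating $\psi$ and multiplying by cutoff functions whose gradients tend to zero uniformly.

(b) Let $Z=-\epsilon^2R-2\epsilon\Delta w+2|\nabla w|^2-2$. By \eqref{eq:evol}, wherever $Z>0$,
\[
\square Z=-2|\epsilon Rc+\nabla^2w|^2-2|\nabla^2w|^2\leq-\frac{(\epsilon R+2\Delta w)^2}m\leq-\frac{Z^2}{m\epsilon^2}.
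\]
Lemma \ref{lem:MP}(b) gives the last assertion. Applied to $\pm w$, it also gives $2|\Delta w|\leq\epsilon(R+\frac m{t-s})+\frac2\epsilon$. Now minimize in $\epsilon$.
\end{proof}

Let $p$ be a Dirac measure, or a compactly supported probability measure with bounded density. The \emph{conjugate heat flow from $p$ at time $T$} is
\[
u(y,s)=\int_MK(x,T;y,s)\,dp(x),\qquad 0<s<T .
\]
Each $u(\cdot,s)$ is a smooth, positive, bounded probability density. Moreover $\square^*u=0$ and $\int\psi u\,dv_s=\int(P_{s,t}\psi)u\,dv_t$. As $s\to T$, the measures $u\,dv_s$ converge weakly to $p$, because $|P_{s,T}\psi-\psi|\leq(T-s)\sup|\Delta\psi|$ for $\psi\in C_c^\infty(M)$. Set
\[
f=-\log u,\qquad S(s)=\int_Mfu\,dv_s,\qquad \F(s)=\int_M(R+|\nabla f|^2)u\,dv_s\geq-\frac m{2s}.
\]
If $p=\varphi^2dv_T$ with $\varphi\in C_c^\infty(M)$, we also put $S(T)=-\int\varphi^2\log\varphi^2dv_T$ and $\F(T)=\int(R\varphi^2+4|\nabla\varphi|^2)dv_T$.

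\begin{proposition}[\textbf{Energy and entropy}]\label{prop:FS}
If $p=\delta_x$, then $\F(s)\leq\frac m{2(T-s)}$. If $p=\varphi^2dv_T$, then for every $\tau_0>0$,
\begin{equation}\label{eq:F}
(\tau_0+T-s)^2\F(s)\leq\frac m2(T-s)+\tau_0^2\F(T).
\end{equation}
In both cases $S$ is finite, and $S(s_1)-S(s_2)=\int_{s_1}^{s_2}\F\,dt$ for $0<s_1<s_2<T$. In the second case $s_2=T$ is allowed.
\end{proposition}

\begin{proof}
Let $\psi\in C_c^\infty(M)$, $w=P_{s,t}\psi$ and $\tau=\tau_0+T-t$. By \eqref{eq:evol}, the function
\[
\Pi=\tau^2R+2\tau\Delta w-|\nabla w|^2-\frac{m\tau}2\qquad\text{satisfies}\qquad\square\Pi=2\Big|\tau Rc+\nabla^2w-\frac g2\Big|^2 .
\]
It is bounded below by Lemma \ref{lem:heat}. Apply \eqref{eq:super} and integrate against $p$. With $\tau=\tau_0+T-s$, we get
\begin{equation}\label{eq:dual}
\int\left(\tau^2R+2\tau\langle\nabla\psi,\nabla f\rangle-|\nabla\psi|^2\right)u\,dv_s\leq\frac m2(T-s)+\int\left(\tau_0^2R+2\tau_0\Delta w-|\nabla w|^2\right)dp .
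\end{equation}
If $p=\varphi^2dv_T$, integration by parts bounds the last integral by $\tau_0^2\F(T)$. If $p=\delta_x$, we let $\tau_0\to0$, and the limit of the last integral is nonpositive. The resulting inequalities extend to compactly supported Lipschitz functions $\psi$.

Take $\psi=-\tau\eta^2(k-f)_+$, where $0\leq\eta\leq1$ is a cutoff function. Then $\nabla\psi=\tau\eta(X-e)$, where $X=\eta1_{\{f<k\}}\nabla f$ and $e=2(k-f)_+\nabla\eta$. Hence
\[
2\tau\langle\nabla\psi,\nabla f\rangle-|\nabla\psi|^2\geq\tau^2(|X|^2-|e|^2).
\]
Recall that $f$ is bounded below. Let $\eta\uparrow1$ with $\sup|\nabla\eta|\to0$, and then let $k\to\infty$. This proves both bounds for $\F$. If $p=\delta_x$, then $S$ is finite by \eqref{eq:poincare}.

For the identity, let $\beta(z)=k\tanh(z/k)$. Let $w_j=P^j_{s_1,t}\chi$, where $\chi\in C_c^\infty(\Omega_j)$ and $0\leq\chi\leq1$. Then
\[
\frac d{dt}\int w_j\beta(f)u\,dv_t=-\int w_j\left\{\beta'R+(\beta'-\beta'')|\nabla f|^2\right\}u\,dv_t+\int_{\partial\Omega_j}\beta(f)u\,\partial_nw_j .
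\]
Here $\partial_nw_j\leq0$. The same formula with $\beta\equiv1$ shows that
\[
\int_{s_1}^{s_2}\int_{\partial\Omega_j}u|\partial_nw_j|\,dt=\int\chi u\,dv_{s_1}-\int w_ju\,dv_{s_2}\longrightarrow0\qquad(j\to\infty).
\]
The bounds for $\F$ and $R$ show that $(|R|+|\nabla f|^2)u$ is integrable over $M\times[s_1,s_2]$. In the second case this holds up to time $T$. Integrate in time, and let $j\to\infty$ and then $\chi\uparrow1$. In the second case we may now let $s_2\to T$, since $u\to\varphi^2$ locally uniformly and the mass is constant. Finally let $k\to\infty$.
\end{proof}

Write $S_{x,t}(s)$ for the entropy of $K(x,t;\cdot,s)$. The pointed Nash entropy \cite{HN} at scale $t/2$ is the scale-invariant quantity
\[
\N(x,t)=S_{x,t}(t/2)-\frac m2\log(2\pi t)-\frac m2 .
\]
Suppose $T=1$ and $u=K(x,1;\cdot,\cdot)$. By Proposition \ref{prop:FS},
\[
|S_{x,1}(s)-S_{x,1}(\tfrac12)|\leq\tfrac m2\,|\log(s(1-s))| .
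\]
By \eqref{eq:poincare}, the variance of $f$ with respect to $u\,dv_s$ is at most $2(1-s)(\frac m{2(1-s)}+\frac m{2s})=\frac ms$. Therefore
\begin{equation}\label{eq:conc}
\int_M\left(\log u+S_{x,1}(\tfrac12)\right)^2u\,dv_s\leq C\omega(s),\qquad\text{where }\ \omega(s):=s^{-1}(1-s)^{-\frac14}.
\end{equation}

We shall also use the nonnegativity of relative entropy. For any conjugate heat flow $u=e^{-f}$ and $s<t\leq T$, $s<T$, it gives
\begin{equation}\label{eq:gibbs}
S_{y,t}(s)\leq P_{s,t}f(y)\qquad\text{for all }y\in M .
\end{equation}
The average of the right side with respect to $u\,dv_t$ (or $p$, if $t=T$) equals $S(s)$.

Following \cite{Wa}, for a bounded open set $\Omega$ let $\bnu(\Omega,g,\tau)$ be the infimum of
\[
\mathcal W(\varphi,\tau_0)=\int\left\{\tau_0(R\varphi^2+4|\nabla\varphi|^2)-\varphi^2\log\varphi^2\right\}dv-\frac m2\log(4\pi\tau_0)-m
\]
over $0<\tau_0\leq\tau$ and $\varphi\in C_c^\infty(\Omega)$ with $\int\varphi^2dv=1$. It is nonincreasing in $\Omega$ and in $\tau$, and it is nonpositive \cite[Proposition 2.2]{Wa}.

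\begin{lemma}[\textbf{Local functional and Nash entropy}, cf. \cite{CMZ}]\label{lem:nuN}
We have $\bnu(\Omega,g(t),t)\geq\inf_\Omega\N(\cdot,t)-C$.
\end{lemma}

\begin{proof}
We may assume $t=T=1$. Let $\tau_0\leq1$, and consider the conjugate heat flow from $\varphi^2dv_1$. By \eqref{eq:F}, we have $\F(s)\leq\frac m{2\tau}+\frac{\tau_0^2}{\tau^2}(\F(1)+\frac m2)$, where $\tau=\tau_0+1-s$ and $\F(1)+\frac m2\geq0$. Hence
\[
S(\tfrac12)\leq S(1)+\frac m2\log\frac{\tau_0+1/2}{\tau_0}+\tau_0\Big(\F(1)+\frac m2\Big)\leq\mathcal W(\varphi,\tau_0)+C .
\]
By \eqref{eq:gibbs}, $\inf_{y\in\Omega}S_{y,1}(\frac12)\leq S(\frac12)$.
\end{proof}

The next lemma is an integral variant of \cite[Theorem 3.3]{Wa}.

\begin{lemma}[\textbf{Local functional and volume}]\label{lem:nuV}
On a complete Riemannian manifold, every ball $B=B(x,r)$ satisfies
\[
I:=r^{-m}\int_B(1+r^2R_+)^{\frac m2}dv\geq c\,e^{\bnu(B,g,r^2)} .
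\]
\end{lemma}

\begin{proof}
Since $\bnu\leq0$, we may assume that $I$ is less than the volume of the Euclidean unit ball. Put $r_j=2^{-j}r$ and $B_j=B(x,r_j)$. Then $|B_0|\leq Ir^m$, while $|B_j|>Ir_j^m$ for large $j$. Choose $j$ with
\[
|B_j|\leq Ir_j^m,\qquad |B_{j+1}|>Ir_{j+1}^m .
\]
Since $\int_BR_+^{m/2}\leq I$, H\"older's inequality gives $\int_{B_j}R_+\leq Ir_j^{m-2}$. Take $\eta\in C_c^\infty(B_j)$ with $0\leq\eta\leq1$, $\eta=1$ on $B_{j+1}$ and $|\nabla\eta|\leq4/r_j$. Let $\varphi=\eta/\|\eta\|_{L^2}$. Then
\[
r_j^2\int(R\varphi^2+4|\nabla\varphi|^2)\leq65\cdot2^m,\qquad-\int\varphi^2\log\varphi^2\leq\log|B_j|\leq\log(Ir_j^m).
\]
Thus $\mathcal W(\varphi,r_j^2)\leq\log I+C$.
\end{proof}

\section{Moving neighborhoods and the comparison of entropies}\label{sec:moving}

Fix $[t_0,t_1]\subset(0,T)$ and a smooth positive function $\lambda$ on $[t_0,t_1]$. Define $\ell$, $a$ and $\Psi$ by
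\begin{equation}\label{eq:ell}
\begin{gathered}
(m-1)(\ell+3)\ell'=\lambda^2,\qquad\ell(t_0)=0,\qquad a=\frac{4\lambda}{(m-1)(\ell+3)},\\
\Psi(r,t)=\left(\sqrt{1+r^2}-\ell(t)\right)_+^2 .
\end{gathered}
\end{equation}
Let $\Omega$ be a bounded domain. Let $q$ be continuous on $\bar\Omega\times[t_0,t_1]$ and smooth on $\Omega\times[t_0,t_1]$, with
\[
q\leq1,\qquad\square q\leq0,\qquad q<0\ \text{ on }\partial\Omega\times[t_0,t_1].
\]
We study the function
\begin{equation}\label{eq:phi}
\phi(y,t)=\max\Big\{0,\ \max_{x\in\bar\Omega}\big[q(x,t)-\Psi(d_t(x,y),t)\big]\Big\}.
\end{equation}
Since $\Psi(\cdot,t_0)\geq1$, we have $\phi(\cdot,t_0)=0$. The inner maximum may be restricted to a fixed compact subset of $\Omega$ without changing $\phi$. Also, $\Psi$ is a nondecreasing $C^{1,1}$ function of $r^2$, and $d_t^2(x,\cdot)$ is locally semiconcave, uniformly for $(x,t)$ in compact sets. Thus $\phi$ is compactly supported and Lipschitz on $M\times[t_0,t_1]$, and it is semiconvex in $y$.

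By the theorems of Rademacher and Alexandrov, for almost every $t$ and almost every $y$, the function $\phi$ is differentiable at $(y,t)$ and $\phi(\cdot,t)$ has a second order expansion at $y$. We compute $\square\phi$ at such points. The distributional Laplacian of a semiconvex function dominates the pointwise one. So, for every smooth positive solution of $\square^*\tilde u=0$,
\begin{equation}\label{eq:duhamel}
\frac d{dt}\int_M\phi\tilde u\,dv_t\leq\int_M(\square\phi)\tilde u\,dv_t\qquad\text{for almost every }t .
\end{equation}

\begin{proposition}[\textbf{Evolution of the moving neighborhood}]\label{prop:move}
Let $u$ be a conjugate heat flow. For almost every $t\in(t_0,t_1)$ there is a measurable function $b\geq0$ on $M$, with $\int b\,dv_t\leq1$, that has the following property. At almost every $y$, either $\square\phi(y,t)\leq0$, or there is $x\in\Omega$ such that
\begin{equation}\label{eq:move}
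\square\phi(y,t)\leq\square q(x,t)+a(t)\left(\lambda(t)+\log\frac{b(y)}{u(x,t)}\right)_+ .
\end{equation}
\end{proposition}

The proof combines a second variation, as in \cite{MT}, with a Jacobian computation of the kind found in \cite{Ca,CMS}.

\begin{proof}
Fix $t$, and write $\Psi(\xi)=\Psi(|\xi|,t)$ for tangent vectors $\xi$. On $\{\sqrt{1+|\xi|^2}>\ell\}$ this function is smooth, and its fiber gradient $D\Psi$ is a diffeomorphism onto an open subset of $TM$. Let $O\subset\Omega$ be the open set where $-\nabla q$ lies in that subset. On $O$ define a smooth vector field $\xi$ and a smooth map $F$ by
\[
D\Psi(\xi)=-\nabla q,\qquad F(x)=\exp_x\xi(x).
\]
By Sard's theorem, almost every $y$ is a regular value of $F$. For such $y$ put
\[
b(y)=\sum_{x\in F^{-1}(y)}\frac{u(x,t)}{|\det dF_x|}.
\]
The area formula gives $\int b\,dv_t\leq1$.

Let $y$ be a regular value at which $\phi$ has the derivatives described above. If $\phi(y,t)=0$, then $(y,t)$ is a minimum point, so $\square\phi\leq0$. Otherwise let $x\in\Omega$ realize the maximum in \eqref{eq:phi}. Let $\gamma:[0,1]\to M$ be a minimizing $g(t)$-geodesic from $x$ to $y$, and put
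\[
d=|\dot\gamma|,\qquad\bar d=\sqrt{1+d^2},\qquad\delta=\bar d-\ell(t).
\]
Since $\Psi(\cdot,t')$ is convex and nondecreasing on $[0,\infty)$, every curve $\alpha:[0,1]\to M$ starting in $\Omega$ satisfies
\begin{equation}\label{eq:action}
q(\alpha(0),t')-\phi(\alpha(1),t')\leq\int_0^1\Psi\left(|\dot\alpha|_{g(t')},t'\right)d\sigma .
\end{equation}
Equality holds for $(\alpha,t')=(\gamma,t)$.

\medskip\noindent\emph{Case 1: $\delta\leq0$.}
For $\alpha=\gamma$, the right side of \eqref{eq:action} is $O(|t'-t|^2)$. Hence $\partial_t\phi=\partial_tq$. For $t'=t$ and $\alpha=\exp_\gamma(\epsilon X)$ with $X$ parallel, we have $|\dot\alpha|^2=d^2+O(\epsilon^2)$, so the right side is $O(\epsilon^4)$. Hence $\Delta q\leq\Delta\phi$. Therefore $\square\phi\leq\square q\leq0$.

\medskip\noindent\emph{Case 2: $\delta>0$.}
Here $\delta^2=q(x,t)-\phi(y,t)<1$. Use a parallel orthonormal frame along $\gamma$, with first vector tangent to $\gamma$ if $d>0$. Then $D\Psi(\dot\gamma)=k\dot\gamma$, and the fiber Hessian of $\Psi$ at $\dot\gamma$ is the constant matrix
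\[
H=\mathrm{diag}(k_1,k,\dots,k),\qquad k=\frac{2\delta}{\bar d},\qquad k_1=\frac{2d^2}{\bar d^2}+\frac{2\delta}{\bar d^3}.
\]
We have $k_1\geq2\delta(1-\bar d^{-2}+\bar d^{-3})\geq\delta$ and $\bar d\leq\ell+1$. Consequently
\begin{equation}\label{eq:trace}
\tr H^{-1}\leq\frac1\delta+\frac{(m-1)\bar d}{2\delta}\leq\frac{(m-1)(\ell+3)}{2\delta}.
\end{equation}
This is where the factor $m-1$ appears.

Differentiating \eqref{eq:action} in $t'$ and using the Ricci flow equation, we get
\begin{equation}\label{eq:time}
\partial_t\phi(y,t)-\partial_tq(x,t)=2\delta\ell'+k\int_0^1Rc(\dot\gamma,\dot\gamma)\,d\sigma .
\end{equation}
The first variation in $\alpha$ gives $\nabla q(x)=-k\dot\gamma(0)$. Hence $x\in O$, $\xi(x)=\dot\gamma(0)$ and $F(x)=y$.

Let $\mathcal R$ be the Jacobi operator along $\gamma$. It is symmetric, $\tr\mathcal R=Rc(\dot\gamma,\dot\gamma)$, and $H\mathcal R=\mathcal RH=k\mathcal R$. The second variation of \eqref{eq:action} along $\exp_\gamma(\epsilon X)$ gives, for every continuous piecewise smooth field $X$,
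\[
Q(X):=\int_0^1\left\{\langle HX',X'\rangle-k\langle\mathcal RX,X\rangle\right\}d\sigma-\nabla^2q(X(0),X(0))+\nabla^2\phi(X(1),X(1))\geq0 .
\]

Let $Y(\sigma)$ be the differential at $x$ of the map $x'\mapsto\exp_{x'}(\sigma\xi(x'))$. Then
\[
Y''+\mathcal RY=0,\qquad Y(0)=\mathrm{Id},\qquad HY'(0)=-\nabla^2q(x),\qquad Y(1)=dF_x .
\]
We claim that $Y(\sigma)$ is invertible for all $\sigma\in[0,1]$. For $\sigma=1$ this holds because $y$ is a regular value. Suppose $Y(\sigma_0)e=0$ with $0<\sigma_0<1$. Let $X=Ye$ on $[0,\sigma_0]$ and $X=0$ afterwards. Integration by parts gives $Q(X)=0$. Since $Q\geq0$, the field $X$ lies in the kernel of $Q$, and so it has no corner. Thus $Y'(\sigma_0)e=0$, which forces $e=0$. This proves the claim.

Put $U=Y'Y^{-1}$ and $J=\det Y(1)>0$. Then $U'+U^2+\mathcal R=0$ and $\int_0^1\tr U\,d\sigma=\log J$. The Wronskian $Y^THY'-(Y')^THY$ is constant and vanishes at $0$, so $HU$ is symmetric. Integration by parts turns $Q(Ye)\geq0$ into $-\nabla^2\phi\leq HU(1)$. Since $HU(0)=-\nabla^2q$, we obtain
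\begin{equation}\label{eq:space}
\Delta q-\Delta\phi\leq\tr HU(1)-\tr HU(0)=-\int_0^1\tr(HU^2)\,d\sigma-k\int_0^1Rc(\dot\gamma,\dot\gamma)\,d\sigma .
\end{equation}
By the symmetry of $HU$ and Cauchy--Schwarz,
\[
\tr(HU^2)=\tr(U^THU)\geq\sum_iH_{ii}U_{ii}^2\geq\frac{(\tr U)^2}{\tr H^{-1}} .
\]
Add \eqref{eq:time} and \eqref{eq:space}. The Ricci terms cancel, and \eqref{eq:ell} and \eqref{eq:trace} give
\[
\square\phi(y,t)-\square q(x,t)\leq2\delta\ell'-\frac{(\log J)^2}{\tr H^{-1}}\leq\frac{2\delta\left(\lambda^2-(\log J)^2\right)}{(m-1)(\ell+3)}\leq a\,(\lambda-\log J)_+ .
\]
In the last step we used $\lambda^2-z^2\leq2\lambda(\lambda-z)$ and $\delta<1$. Finally, $1/J\leq b(y)/u(x,t)$ by the definition of $b$.
\end{proof}

We can now prove the main estimate. Recall that $\omega(t)=t^{-1}(1-t)^{-1/4}\geq1$.

\begin{theorem}[\textbf{Comparison of entropies}]\label{thm:key}
Let $T=1$. Let $u,\tilde u$ be the conjugate heat flows from $p,\tilde p$, and suppose that $d_1\leq L$ on $\supp p\times\supp\tilde p$. Suppose that $E,\tilde E\in\R$ and $B\geq1$ satisfy, for all $0<t<1$,
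\begin{equation}\label{eq:hyp}
\int_M(\log u+E)^2u\,dv_t\leq B\omega(t),\qquad\int_M(\log\tilde u+\tilde E)_+^2\,\tilde u\,dv_t\leq B\omega(t).
\end{equation}
Then
\[
\tilde E-E\leq\sqrt{\frac{m-1}2}\,(L+4)+24N,\qquad\text{where }N=216B .
\]
\end{theorem}

\begin{proof}
Put $\Phi=\tilde E-E$ and $\epsilon(t)=Nt^{-3/4}$. We may assume $\Phi>6N$. Define $t_0\in(0,1)$ by $6\epsilon(t_0)=\Phi$, and let
\[
\lambda=\Phi-3\epsilon\in[\Phi/2,\Phi]\qquad\text{on }[t_0,1].
\]
The solution of \eqref{eq:ell} satisfies
\begin{equation}\label{eq:ell2}
(\ell(t)+3)^2=9+\frac2{m-1}\int_{t_0}^t\lambda^2\,dt'\geq\frac{\Phi^2(t-t_0)}{2(m-1)} .
\end{equation}
Hence $a\leq6(t-t_0)^{-1/2}$. Using $t^{-1/4}\leq(t-t_0)^{-1/4}$, we find
\begin{equation}\label{eq:small}
\int_{t_0}^1\frac a\epsilon\,B\omega\,dt\leq\frac{6B}N\int_{t_0}^1(t-t_0)^{-\frac34}(1-t)^{-\frac14}dt=\frac{6\sqrt2\,\pi B}N\leq\frac18 .
\end{equation}

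\noindent\emph{Step 1: the choice of $q$.}
Fix $t_1\in(t_0,1)$ and let $\Theta=\frac a\epsilon(\log u+E)^2$. This function is smooth and nonnegative. For $\chi\in C_c^\infty(\Omega_j)$ with $0\leq\chi\leq1$, set
\[
q(\cdot,t)=-1+2P^j_{t_0,t}\chi-\int_{t_0}^tP^j_{s,t}\Theta(\cdot,s)\,ds .
\]
Then $q\leq1$, $\square q=-\Theta$ in $\Omega=\Omega_j$, and $q=-1$ on $M\setminus\Omega$. By \eqref{eq:hyp} and \eqref{eq:small},
\[
\int qu\,dv_{t_1}\geq-1+2\int(P^j_{t_0,t_1}\chi)u\,dv_{t_1}-\frac18 .
\]
The integral on the right tends to $1$ as $j\to\infty$ and then $\chi\uparrow1$. So we can fix $\chi$ and $j$ such that
\begin{equation}\label{eq:q}
\int qu\,dv_{t_1}\geq\frac34 .
\end{equation}

\noindent\emph{Step 2: the flow $\tilde u$ hardly sees $\phi$.}
Let $\phi$ be defined by \eqref{eq:phi}. In \eqref{eq:move} write
\[
\lambda+\log\frac{b(y)}{u(x)}=\big[-\log u(x)-E-\epsilon\big]+\big[\log\tilde u(y)+\tilde E-\epsilon\big]+\Big[\log\frac{b(y)}{\tilde u(y)}-\epsilon\Big].
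\]
We use the inequalities $(z-\epsilon)_+\leq z_+^2/\epsilon$ and $(\log z-\epsilon)_+\leq z/\epsilon$. The first bracket contributes at most $\Theta(x,t)$ to \eqref{eq:move}, and this is cancelled by $\square q=-\Theta$. Hence, for almost every $t$ and almost every $y$,
\[
\square\phi\leq\frac a\epsilon\left\{(\log\tilde u+\tilde E)_+^2+\frac b{\tilde u}\right\}.
\]
Since $\phi(\cdot,t_0)=0$, it follows from \eqref{eq:duhamel}, \eqref{eq:hyp} and \eqref{eq:small} that
\begin{equation}\label{eq:ph}
\int\phi\tilde u\,dv_{t_1}\leq\int_{t_0}^{t_1}\frac a\epsilon(B\omega+1)\,dt\leq\frac14 .
\end{equation}

\noindent\emph{Step 3: conclusion.}
The difference $q(x,t_1)-\phi(y,t_1)$ is at most $1$. It is nonpositive whenever $\sqrt{1+d_{t_1}^2(x,y)}\leq\ell(t_1)$. By \eqref{eq:q} and \eqref{eq:ph}, the set
\[
\Big\{(x,y):\ \sqrt{1+d_{t_1}^2(x,y)}>\ell(t_1)\Big\}
\]
therefore has measure at least $\frac12$ for $(u\,dv_{t_1})\otimes(\tilde u\,dv_{t_1})$. This holds for every $t_1\in(t_0,1)$. As $t_1\to1$, the product measure converges weakly to $p\otimes\tilde p$, and $d_{t_1}\to d_1$ locally uniformly. Thus $\ell(1)\leq\sqrt{1+L^2}\leq L+1$. Now \eqref{eq:ell2} yields
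\[
\sqrt{\frac{m-1}2}\,(L+4)\geq\Big(\int_{t_0}^1\lambda^2dt\Big)^{\frac12}\geq\int_{t_0}^1\lambda\,dt\geq\int_0^1(\Phi-6\epsilon)\,dt=\Phi-24N .
\]
Here we used that $\Phi-6\epsilon\leq0$ on $(0,t_0]$.
\end{proof}

\section{The relative volume comparison}\label{sec:volume}

Theorem \ref{thm:key} gives sharp large-scale forms of Bamler's two estimates \cite[Theorems 8.1 and 5.9]{Ba}.

\begin{theorem}[\textbf{Volume growth and Nash entropy}]\label{thm:Nash}
For all $x,y\in M$, $t\in(0,T]$ and $\rho>0$,
\begin{align}
|B_t(x,\rho)|_t&\leq C\,t^{\frac m2}\exp\left(\N(x,t)+h_t\rho\right),\label{eq:growth}\\
|\N(x,t)-\N(y,t)|&\leq h_t\,d_t(x,y)+C .\label{eq:lip}
\end{align}
\end{theorem}

\begin{proof}
By scaling, assume $t=T=1$. Take $p=\delta_x$ and $E=S_{x,1}(\frac12)$. The first condition in \eqref{eq:hyp} is then \eqref{eq:conc}.

For \eqref{eq:growth}, let $\tilde p$ be the normalized volume measure of $B_1(x,\rho)$, and let $\tilde E=\log|B_1(x,\rho)|_1$. By \eqref{eq:mass}, $\log\tilde u(\cdot,s)+\tilde E\leq\frac m2\log\frac1s$. So the second condition holds with $B=C$. Apply Theorem \ref{thm:key} with $L=\rho$.

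For \eqref{eq:lip}, take $\tilde p=\delta_y$, $\tilde E=S_{y,1}(\frac12)$ and $L=d_1(x,y)$, and use \eqref{eq:conc} again. Then exchange $x$ and $y$.
\end{proof}

Lemma \ref{lem:nuN} and \eqref{eq:lip} give $\bnu(B_t(x,\sqrt t),g(t),t)\geq\N(x,t)-C$. By Lemma \ref{lem:nuV}, it follows that
\begin{equation}\label{eq:lower}
r^{-m}\int_{B_t(x,r)}(1+r^2R_+)^{\frac m2}dv_t\geq c\,e^{\N(x,t)}\qquad\text{for }0<r\leq\sqrt t .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:BG}]
Suppose first that $r\leq\sqrt t$. Let $r_1=\min\{\rho,\sqrt t\}$, so that $r_1\geq r$. Apply \eqref{eq:growth} and \eqref{eq:lower} to the flow on $(t-r_1^2,t]$, translated to start at time zero. Eliminating the Nash entropy, we get
\[
|B_t(x,\rho)|_t\leq C\,r_1^m\,e^{h_1\rho/r_1}\,r^{-m}\int_{B_t(x,r)}(1+r^2R_+)^{\frac m2}dv_t .
\]
Since $r_1^me^{h_1\rho/r_1}\leq CV_t(\rho)$ and $V_t(r)\leq Cr^m$, this is \eqref{eq:BG}.

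Now suppose $r>\sqrt t$, and scale so that $t=1$. Let $\{x_i\}$ be a maximal $1$-separated subset of $B_1(x,r-\frac12)$. The balls $B_1(x_i,\frac12)$ are disjoint and lie in $B_1(x,r)$. Every point of $B_1(x,\rho)$ is within distance $\rho-r+1$ of $\bar B_1(x,r-1)$. Hence the balls $B_1(x_i,\rho-r+2)$ cover $B_1(x,\rho)$. By the first case,
\[
|B_1(x,\rho)|_1\leq Ce^{h_1(\rho-r)}\sum_i\int_{B_1(x_i,\frac12)}(1+R_+)^{\frac m2}dv_1\leq C\,\frac{V_1(\rho)}{V_1(r)}\int_{B_1(x,r)}(1+R_+)^{\frac m2}dv_1 .
\]
This proves \eqref{eq:BG}. Letting $r\to0$ gives $|B_t(x,\rho)|_t\leq CV_t(\rho)$. If $R\leq r^{-2}+t^{-1}$ on $B_t(x,r)$, then $\min\{r^2,t\}R_+\leq2$ there, and the last assertion follows.
\end{proof}

\begin{remark}
We have not determined the best constant $C(m)$. In particular, we do not know whether the exact Bishop inequality $|B_t(x,\rho)|_t\leq V_t(\rho)$ holds on every complete Ricci flow.
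\end{remark}

\section{The no-local-collapsing theorems and their sharpness}\label{sec:nlc}

\begin{proof}[Proof of \eqref{eq:NLC}]
Assume $r_0=1$. By \eqref{eq:base}, the metrics $g(t)$ are uniformly equivalent on $B_0(x_0,1)$. The classical Bishop--Gromov inequality at time zero therefore gives
\[
|B_t(x_0,r_1)|_t\geq c\,v\,r_1^m\qquad\text{for }0<r_1\leq1,\ \ 0\leq t\leq1 .
\]
Take $r_1=\max\{r,\sqrt t\}$ and $\rho=d_t(x_0,x)+r_1$. Then $B_t(x,\rho)\supset B_t(x_0,r_1)$, and
\[
\frac{V_t(r)}{V_t(\rho)}\geq c\Big(\frac r{r_1}\Big)^me^{-h_td_t(x_0,x)} .
\]
Now apply Theorem \ref{thm:BG}.
\end{proof}

For Theorem \ref{thm:WL} we must carry the Nash entropy along a worldline. In \cite{Ji}, the distance from the worldline to the bulk of the heat kernel is estimated in terms of the reduced length and the entropy. The Laplacian bound \eqref{eq:lap}, whose idea goes back to Bamler--Zhang \cite{BZ}, gives an estimate that involves neither.

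\begin{proposition}[\textbf{Nash entropy along a worldline}]\label{prop:world}
With the notation of Theorem \ref{thm:WL},
\[
\N(x_0,t)\geq\N(x_0,s)-\sqrt{m-1}\,\Lambda-C .
\]
\end{proposition}

\begin{proof}
Assume $s=1<t\leq2$. Let $\psi\in C_c^\infty(M)$ with $|\nabla\psi|_{g(1)}\leq1$. By Lemma \ref{lem:heat}, the solution $w=P_{1,t'}\psi$ satisfies
\[
|\partial_{t'}w|=|\Delta w|\leq\sqrt{2R_+}+\sqrt{2m/(t'-1)} .
\]
Integrating at the point $x_0$ gives $|P_{1,t}\psi(x_0)-\psi(x_0)|\leq\sqrt2\Lambda+2\sqrt{2m}$. Let $\psi$ approximate $(k-d_1(x_0,\cdot))_+$, and let $k\to\infty$. We obtain
\begin{equation}\label{eq:center}
\int_Md_1(x_0,y)K(x_0,t;y,1)\,dv_1(y)\leq\sqrt2\,\Lambda+2\sqrt{2m}.
\end{equation}
By \eqref{eq:lip}, $S_{y,1}(\frac12)\geq S_{x_0,1}(\frac12)-h_1d_1(x_0,y)-C$. Average this with respect to $K(x_0,t;y,1)\,dv_1(y)$. By \eqref{eq:gibbs} and \eqref{eq:center},
\[
S_{x_0,t}(\tfrac12)\geq S_{x_0,1}(\tfrac12)-\sqrt{m-1}\,\Lambda-C .
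\]
Finally, Proposition \ref{prop:FS} gives $S_{x_0,t}(\frac t2)\geq S_{x_0,t}(\frac12)-\frac m2\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WL}]
By \eqref{eq:growth} with $\rho=\sqrt s$, we have $\N(x_0,s)\geq\log v-C$. Proposition \ref{prop:world} and \eqref{eq:lip} then give
\[
\N(x,t)\geq\log v-\sqrt{m-1}\,\Lambda-h_td_t(x_0,x)-C .
\]
Now use \eqref{eq:lower}.
\end{proof}

By Lemma \ref{lem:nuN}, the same argument bounds Wang's local functional. For every $D>0$,
\[
\bnu(B_t(x_0,D),g(t),t)\geq\log v-\sqrt{m-1}\,\Lambda-h_tD-C .
\]

We turn to sharpness. Let $(\mathbb T,g_{\mathbb T})$ be the flat torus $\R^{m-1}/(10\mathbb Z)^{m-1}$. On $\R\times\mathbb T$ consider the expanding cusp
\[
g(t)=2(m-1)t\,(dz^2+e^{-2z}g_{\mathbb T}).
\]
Here $R<0$, so $\Lambda=0$. For $z(x)\geq0$, the ratio $t^{-m/2}|B_t(x,\sqrt t)|_t$ equals $e^{-(m-1)z(x)}$ up to dimensional factors. If $x$ and $x_0$ lie on the same $z$-line and $z(x)\geq z(x_0)\geq0$, then $h_td_t(x_0,x)=(m-1)(z(x)-z(x_0))$. So the two sides of \eqref{eq:WL} are comparable at $r=\sqrt t$, for arbitrarily small $v$ and all distances. We make no claim about the coefficient of $\Lambda$.

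This flow is singular at time zero, so it does not satisfy \eqref{eq:base}. We remedy this by attaching a flat end.

\begin{proposition}[\textbf{Sharpness under Wang's hypotheses}]\label{prop:sharp}
For every $\epsilon>0$ there is a complete Ricci flow of bounded curvature on $(\R\times\mathbb T)\times[0,1]$ with the following properties. It satisfies \eqref{eq:base} at some $x_0$, with $r_0=1$ and with $v$ the volume of the Euclidean unit ball. There are points $x_i$ with $d_1(x_0,x_i)\to\infty$ and $R(\cdot,1)<0$ on $B_1(x_i,1)$, such that
\[
\limsup_{i\to\infty}\frac{\log|B_1(x_i,1)|_1}{d_1(x_0,x_i)}\leq-\sqrt{\frac{m-1}{2(1+\epsilon)}} .
\]
\end{proposition}

\begin{proof}
Let $g(0)=dz^2+e^{2w_0(z)}g_{\mathbb T}$, where $w_0$ is smooth, $w_0=0$ for $z\leq0$, and $w_0=-z/\sqrt{2(m-1)\epsilon}$ for $z\geq1$. The curvature and all its derivatives are bounded. By Shi \cite{Sh}, a complete Ricci flow starts from $g(0)$ and continues as long as its curvature stays bounded. Complete flows of bounded curvature are unique \cite{CZ}. Applying this on the universal cover, we see that the flow has the form
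\[
g(t)=e^{2\zeta(z,t)}dz^2+e^{2w(z,t)}g_{\mathbb T}.
\]
Let a prime denote the derivative in arclength along the $z$-lines. The curvature tensor is determined by the sectional curvatures $-w'^2$ and $-w''-w'^2$. Moreover,
\[
\partial_tw=\Delta w=w''+(m-1)w'^2,\qquad R=-2(m-1)\Delta w+(m-1)(m-2)w'^2 .
\]
Since $\square|\nabla w|^2=-2|\nabla^2w|^2\leq-2(m-1)|\nabla w|^4$, Lemma \ref{lem:MP}(b) gives $|w'|\leq\sup|w_0'|$. Applying \eqref{eq:lap} to a multiple of $w$, we get
\[
|\Delta w|^2\leq C_0(|\Delta w|+1+t^{-1}),
\]
where $C_0$ depends only on $m$ and $w_0$. So the curvature cannot blow up in finite time, and the flow exists on $[0,1]$.

Let $z_i\to\pm\infty$. Pull back the flow on the universal cover by the maps $(z,\theta)\mapsto(z+z_i,e^{-w_0(z_i)}\theta)$. On each compact set, the initial metric is eventually a fixed flat metric or a fixed hyperbolic metric, respectively. By Shi's derivative estimates, subsequences converge smoothly on $[0,1]$ to complete flows of bounded curvature with these initial data. By uniqueness, the limits are the static flat flow and the hyperbolic flow with scale factor $1+t/\epsilon$.

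Therefore $|Rm|\to0$ as $z\to-\infty$, uniformly in $t$. So \eqref{eq:base} holds if $z(x_0)$ is sufficiently negative. As $z\to+\infty$, we have $R(\cdot,1)<0$ and $w'(\cdot,1)\to-1/\sqrt{2(m-1)(1+\epsilon)}$. Let $x_i$ tend to this end along the $z$-line through $x_0$. Then $d_1(x_0,x_i)$ is the arclength along that line, and $|B_1(x_i,1)|_1\leq C_1e^{(m-1)w(x_i,1)}$ with $C_1$ independent of $i$. The conclusion follows.
\end{proof}

Since $\epsilon$ is arbitrary, this completes the proof of Theorem \ref{thm:NLC}. It also shows that no bound polynomial in the distance holds under \eqref{eq:base}.

\section{Ricci flow on closed hyperbolic manifolds}\label{sec:hyp}

Let $(M^m,g_{hyp})$ be a closed hyperbolic manifold with $m\geq3$. Schoen \cite{Sc} conjectured that every metric on $M$ with $R\geq-m(m-1)$ has volume at least $\Vol(M,g_{hyp})$. Corollary \ref{cor:ent} gives this inequality whenever the Ricci flow from the metric exists for all time.

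\begin{corollary}[\textbf{Volume and existence time}]
Every Ricci flow $\{(M,g(t)),\,0\leq t\leq T\}$ satisfies
\[
\Vol(M,g(t))\geq\left(2(m-1)t\right)^{\frac m2}\Vol(M,g_{hyp}).
\]
If $R(\cdot,0)\geq-m(m-1)$, then
\[
\Vol(M,g(0))\geq\left(\frac{2(m-1)T}{1+2(m-1)T}\right)^{\frac m2}\Vol(M,g_{hyp}).
\]
\end{corollary}

\begin{proof}
Besson--Courtois--Gallot \cite{BCG} proved that $\ent(g)^m\Vol(M,g)\geq(m-1)^m\Vol(M,g_{hyp})$ for every metric $g$ on $M$. Together with Corollary \ref{cor:ent}, this gives the first inequality. If $R(\cdot,0)\geq-m(m-1)$, the maximum principle gives $R\geq-\frac{m(m-1)}{1+2(m-1)t}$. Hence $\Vol(M,g(T))\leq(1+2(m-1)T)^{m/2}\Vol(M,g(0))$, and the second inequality follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem{BZ} R. Bamler, Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).
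\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).
\bibitem{BGG} F. Bolley, I. Gentil, A. Guillin, \emph{Dimensional contraction via Markov transportation distance}, J. London Math. Soc. 90 (2014).
\bibitem{Ca} X. Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 50 (1997).
\bibitem{CMZ} P.-Y. Chan, Z. Ma, Y. Zhang, \emph{A local Sobolev inequality on Ricci flow and its applications}, arXiv:2111.05517.
\bibitem{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem{CZ} B.-L. Chen, X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).
\bibitem{Chow} B. Chow et al., \emph{The Ricci flow: techniques and applications, Part III}, Amer. Math. Soc., 2010.
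\bibitem{CMS} D. Cordero-Erausquin, R. McCann, M. Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. 146 (2001).
\bibitem{HN} H.-J. Hein, A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{HP1} S. Huang, Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.
\bibitem{HP2} S. Huang, Z. Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.
\bibitem{Ji} W. Jian, \emph{On the improved no-local-collapsing theorem of Ricci flow}, arXiv:2107.12515.
\bibitem{KSX} D. Kazaras, A. Song, K. Xu, \emph{Scalar curvature and volume entropy of hyperbolic 3-manifolds}, arXiv:2312.00138.
\bibitem{KS} E. Kopfer, K.-T. Sturm, \emph{Heat flow on time-dependent metric measure spaces and super-Ricci flows}, Comm. Pure Appl. Math. 71 (2018).
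\bibitem{MT} R. McCann, P. Topping, \emph{Ricci flow, entropy and optimal transportation}, Amer. J. Math. 132 (2010).
\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Sc} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989.
\bibitem{Sh} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem{TZ} G. Tian, Z. Zhang, \emph{Relative volume comparison of Ricci flow and its applications}, arXiv:1802.09506.
\bibitem{Wa} B. Wang, \emph{The local entropy along Ricci flow---Part A: the no-local-collapsing theorems}, arXiv:1706.08485.
\bibitem{Zh} Q. S. Zhang, \emph{Sobolev inequalities, heat kernels under Ricci flow, and the Poincar\'e conjecture}, CRC Press, 2011.
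\end{thebibliography}

\end{document}
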